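\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\de}{\delta}
\newcommand{\ls}{\lesssim}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\tw}{\tilde w}
\newcommand{\cB}{\mathcal B}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\sech}{\operatorname{sech}}

\begin{document}
\title{\bf On asymptotic stability of kinks\\ with a threshold resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider the relativistic wave equation with a double-well potential on the
line and prove that its kink is asymptotically stable under all small
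perturbations of finite energy. The data need no symmetry and no weighted decay,
and the linearized operator may have a resonance at the edge of its continuous
spectrum. We assume that the two vacua are not focusing and that the internal
modes, if any, obey the Fermi Golden Rule. The solution approaches a moving kink
uniformly on the whole line and in local energy norms. The main tool is a lower
bound for space-time averages of the pressure, which makes the Airy potential of
the stress-energy tensor almost convex.
\end{abstract}

\section{Introduction}

We study the long-time behaviour, near a kink, of real solutions to
\begin{equation}\label{e}
\ddot\psi(x,t)=\psi''(x,t)-U'(\psi(x,t)),\qquad x\in\R .
\end{equation}
{\bf Condition U1.} {\it The potential $U$ is smooth, and for some $a_-<a_+$}
$$
U(a_\pm)=U'(a_\pm)=0,\qquad U''(a_\pm)=m_\pm^2>0,\qquad U>0\ \ \mbox{on}\ (a_-,a_+).
$$
The kink is an increasing solution of $s''=U'(s)$ with $s(\pm\infty)=a_\pm$.
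Linearization at the kink leads to the operator
$$
H=-\frac{d^2}{dx^2}+V(x),\qquad V=U''(s).
$$
Its continuous spectrum is $[m^2,\infty)$, where $m=\min m_\pm$. It has finitely
many eigenvalues $0=\mu_0^2<\mu_1^2<\dots<\mu_N^2<m^2$, with real normalized
eigenfunctions $\vp_0,\dots,\vp_N$. Here $\vp_0$ is a multiple of $s'$, and
$\vp_1,\dots,\vp_N$ are the internal modes. A {\it threshold resonance} is a
bounded solution $\vp_*\ne0$ of $H\vp_*=m^2\vp_*$.
\medskip\\
{\bf Condition U2.} {\it The vacua are not focusing:}
\begin{equation}\label{U2}
\sigma_\pm:=3U''(a_\pm)U''''(a_\pm)-5U'''(a_\pm)^2\ge0 .
\end{equation}
This says that, to leading order, the frequency of small oscillations around
$a_\pm$ does not decrease with their amplitude.
\medskip\\
{\bf Condition U3.} {\it For $j=1,\dots,N$ we have $2\mu_j>m$, and there is a
bounded real solution $\Upsilon_j$ of $H\Upsilon_j=4\mu_j^2\Upsilon_j$ with}
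\begin{equation}\label{FGR}
\int U'''(s)\,\vp_j^2\,\Upsilon_j\,dx\ne0 .
\end{equation}
This is the Fermi Golden Rule \cite{Sig,SW}. It is void if $N=0$.
{\it Nothing is assumed about the point $m^2$.}

Our main result is that every solution starting near $(s,0)$ in $H^1\times L^2$
has the asymptotics
\begin{equation}\label{Si}
\psi(x,t)\sim s\big(\gamma_\pm(x-\xi_\pm(t))\big),\qquad
\dot\xi_\pm(t)\to v_\pm,\qquad t\to\pm\infty,
\end{equation}
where $\gamma_\pm=(1-v_\pm^2)^{-1/2}$. The remainder tends to zero in
$L^\infty(\R)$ and in local energy norms.

Condition U2 cannot be dropped. The sine-Gordon potential satisfies U1 and U3,
but has wobbling kinks arbitrarily close to $s$ \cite{Seg,AMP}. The quartic
potential $U_0=(1-\psi^2)^2/4$ is also focusing. {\it We do not settle the
stability of its kink under non-odd perturbations.} In Appendix~C we give
potentials satisfying U1--U3, arbitrarily close to $U_0$ in $C^2[-1,1]$, which
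have one odd internal mode and an even resonance, as $U_0$ does. We also give a
polynomial example with a resonance.

The earlier work falls into three groups.
\medskip\\
$\bullet$ {\it Weighted data.} Kopylova and Komech \cite{KK1} proved asymptotic
stability and scattering for odd localized perturbations, with one internal mode
and no odd resonance. Their potentials are quadratic near the vacua up to an error
of order $14$, so that U2 holds with $\sigma_\pm=0$. They treated moving kinks
without internal modes in \cite{KK2}. Less flat potentials are considered in
\cite{GP,DM,CDKP}.
\medskip\\
$\bullet$ {\it The energy space.} Orbital stability is due to Henry, Perez and
Wreszinski \cite{HPW}. Kowalczyk, Martel and Mu\~noz \cite{KMM} proved asymptotic
stability for $U_0$ in the odd class; see \cite{KM,CM} for other potentials.
General perturbations are treated under repulsivity conditions by Kowalczyk,
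Martel, Mu\~noz and Van Den Bosch \cite{KMMV} for $N=0$, and by Chen, Li and Yang
\cite{CLY} for $N=1$. In these papers the resonance is excluded by hypothesis or
by parity, and the convergence is on bounded intervals. The paper \cite{CLY} also
reports a preprint of Kowalczyk and Martel on moving kinks with several internal
modes, which we have not seen.
\medskip\\
$\bullet$ {\it Threshold resonances.} The sine-Gordon kink is asymptotically
stable for weighted data; the proofs in \cite{LS1,CL} use null structures of that
equation. Without them, a resonance may slow the dispersive decay \cite{LLSS}. For
the resonant soliton of the cubic Klein--Gordon equation, L\"uhrmann and Schlag
\cite{LS2} and, in the energy space, Palacios and Pusateri \cite{PP} obtained
bounds on exponentially long time intervals.
\medskip

To our knowledge, no kink with a threshold resonance was previously known to be
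asymptotically stable under all small perturbations of finite energy. The proof
rests on the following points.
\medskip\\
i) The amplitude of the resonance is treated as one more discrete mode. It needs no
Fermi Golden Rule. Since the perturbation lies in $L^2$ and $\vp_*$ does not, the
fourth power of this amplitude is controlled by the gradient of the radiation.
\medskip\\
ii) We bound from below the integral of the pressure over a box of width $R$ and
duration $R^2$, with an error independent of $R$. The size of the data stays fixed
while $R\to\infty$. Condition U2 enters through a normal form at the vacua.
\medskip\\
iii) Used in all Lorentz frames, this bound makes the Airy potential almost convex
along timelike lines. This gives the limit velocity, and a matching upper bound
for the pressure at late times.
\medskip\\
iv) Energy remaining near a point would contribute a fixed amount to the pressure
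at each dyadic scale below $R$. This contradicts the upper bound.
\medskip

Several ingredients are borrowed. The virial multiplier and the localized test
function for the Fermi Golden Rule come from \cite{KMM,KM}. Normal forms for the
discrete modes are used as in \cite{SW,KK1}. Ifrim and Tataru \cite{IT} exploit a
defocusing sign to control small non-localized waves. The Airy potential is
classical in elasticity; positivity of divergence-free tensors is used by Serre
\cite{Ser}, and the stress-energy tensor is used to prove decay on the line by
Lindblad and Tao \cite{LT}.

Section 2 states the theorem. Sections 3 and 4 contain the linearization and the
decomposition of the dynamics. Normal forms are treated in Section 5, the pressure
estimates in Section 6, and the asymptotics \eqref{Si} in Section 7. Two
propositions are proved in Appendices A and B, and Appendix C gives the examples.

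\section{Main results}

We write $\|\cdot\|$ and $\lb\cdot,\cdot\rb$ for the norm and the pairing of $L^2(\R)$.

\begin{theorem}\label{main}
Let U1--U3 hold. There is $\de_0>0$ with the following property. If
$$
\|\psi(\cdot,0)-s\|_{H^1}+\|\dot\psi(\cdot,0)\|\le\de_0,
$$
then the solution of \eqref{e} is global, and there are $v_\pm\in(-1,1)$ and
$\xi_\pm\in C^1(\R)$ such that, as $t\to\pm\infty$, we have $\dot\xi_\pm(t)\to v_\pm$,
\begin{equation}\label{unif}
\sup_{x\in\R}\big|\psi(x+\xi_\pm(t),t)-s(\gamma_\pm x)\big|\to0,
\end{equation}
and, for every $L>0$,
\begin{equation}\label{loc}
\big\|(\psi',\dot\psi)(\cdot+\xi_\pm(t),t)-(1,-v_\pm)\,\gamma_\pm s'(\gamma_\pm\cdot)
\big\|_{L^2(-L,L)}\to0 .
\end{equation}
\end{theorem}

\begin{remarks}\rm
i) The data enter only through the energy bound \eqref{small} below. Data close to
a moving kink satisfy this bound in the rest frame of that kink, so the theorem
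applies there.

ii) Unlike \cite{KK1}, we assert no decay rate and no scattering to a free wave.
Our hypotheses allow long-range nonlinearities at the vacua.
\end{remarks}

By time reversal it is enough to treat $t\to+\infty$. We recall some standard facts.

Near $[a_-,a_+]$ we have $U=b^2/2$, where $b$ is smooth, positive on $(a_-,a_+)$,
and has simple zeros at $a_\pm$. Thus $s'=b(s)$. By \eqref{orb} below, our
solutions stay near this interval. We may therefore modify $b$ away from it, so that
$b<0$ outside $[a_-,a_+]$ and $b$ is affine near $\pm\infty$. Then $U'$ is
Lipschitz, and \eqref{e} is globally well posed in $(s+H^1)\times L^2$. The
identities derived below for smooth solutions extend to this space by approximation.

The energy density, momentum density and pressure are
$$
e=\tfrac12(\dot\psi^2+\psi'^2)+U(\psi),\qquad p=-\dot\psi\psi',\qquad
T=\tfrac12(\dot\psi^2+\psi'^2)-U(\psi).
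$$
They satisfy $\dot e+p'=0$ and $\dot p+T'=0$. Let $\Sigma$ be a primitive of $b$.
We also use the Bogomolny density
\begin{equation}\label{bog}
d=\tfrac12\dot\psi^2+\tfrac12(\psi'-b(\psi))^2=e-\partial_x\Sigma(\psi).
\end{equation}
The energy is $E=M+\int d\,dx$, where $M=\Sigma(a_+)-\Sigma(a_-)=\|s'\|^2$. Each of
$e$, $e-p$ and $d$ is a nonnegative conserved density which dominates the modulus
of its current. Hence each propagates with speed at most one.

By {\it frame $c$} we mean the Lorentz frame moving with velocity $c\in(-1,1)$. In
it, $\psi$ is again a solution in $(s+H^1)\times L^2$, with energy
$(1-c^2)^{-1/2}(E-c\int p\,dx)$.

The hypothesis of Theorem \ref{main} implies
\begin{equation}\label{small}
E\le M+\de^2
\end{equation}
with $\de=O(\de_0)$. Conversely, if \eqref{small} holds with small $\de$, then at
every time $(\psi,\dot\psi)$ is $O(\de)$-close in $H^1\times L^2$ to a translate of
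$(s,0)$ \cite{HPW,KMMV}. Indeed, $\psi'-b(\psi)=O(\de)$ in $L^2$, and the zeros
$a_\pm$ of $b$ are exponentially stable for the equation $\psi'=b(\psi)$ as
$x\to\pm\infty$. From now on we assume \eqref{small}.

Throughout, $\zeta$ is a smooth even cutoff with $0\le\zeta\le1$, equal to $1$ on
$[-1,1]$ and supported in $[-2,2]$, and $\zeta_r(x)=\zeta(x/r)$. We denote by $S$
the convolution in $x$ with a fixed even nonnegative function in $C_0^\infty(-1,1)$
of integral one.

\section{Linearization at the kink}

\subsection{Linearized equation}

By the implicit function theorem there is $y\in C^2(\R)$ such that
$$
\psi(x+y(t),t)=s(x)+u(x,t),\qquad \dot\psi(x+y(t),t)=q(x,t)-\dot y(t)s'(x),
$$
\begin{equation}\label{orb}
\lb u,s'\rb=0,\qquad \|u\|_{H^1}+\|q\|+|\dot y|\ls\de .
\end{equation}
Equation \eqref{e} becomes
\begin{equation}\label{uq}
\dot u=q+\dot yu',\qquad
\dot q=-Hu-\mathcal N+\dot yq'+\ddot ys'-\dot y^2s'',
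\end{equation}
where $\mathcal N(x,u)=U'(s+u)-U'(s)-Vu$. We put
$F(x,u)=\int_0^u\mathcal N(x,\lambda)\,d\lambda$.

\subsection{Spectrum of the linearized equation}

If a resonance $\vp_*$ exists, it is unique up to a factor and we take it real. It
converges exponentially to limits $\ell_\pm$ at $\pm\infty$, and $\ell_\pm\ne0$
exactly when $m_\pm=m$. In this case put $\mu_*=m$ and $J=\{1,\dots,N,*\}$.
Otherwise put $J=\{1,\dots,N\}$ and $\ell_\pm=0$, and omit all terms with index
$*$. Let $J_0=J\cup\{0\}$. By U3,
\begin{equation}\label{freq}
m/2<\mu_j\le m,\qquad j\in J .
\end{equation}
Set $g_j=\vp_j$ for $j\ne*$, and choose $g_*\in C_0^\infty$ so that
$\lb\vp_i,g_j\rb=\de_{ij}$ for all $i,j\in J_0$.

Fix $\kappa>0$ so small that $\vp_0,\dots,\vp_N,\vp_*'$ and their derivatives are
$O(e^{-6\kappa|x|})$. Call a function {\it localized} if it and its derivatives are
$O(e^{-5\kappa|x|})$. Put $\rho=\sech\kappa x$.

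\subsection{A uniform estimate for the linearized operator}

The next estimate holds at all frequencies, the threshold included. It is proved in
Appendix A.

\begin{pro}\label{obs}
For every $\ve>0$ there is $B\ge1$ with the following property. Let $\omega\in\R$
and $c_j\in\mathbb C$. Let $w\in H^1_{\rm loc}$ satisfy $e^{-|x|/B}w'\in L^2$ and
$\lb w,g_j\rb=0$ for $j\in J_0$. Then
$$
\|\rho w\|\le\ve\|e^{-|x|/B}w'\|
+\frac{B}{1+\omega^2}\Big\|(H-\omega^2)w-\sum_{j\in J_0}c_j\vp_j\Big\|_{H^{-1}(-B,B)} .
$$
\end{pro}

\section{Decomposition of the dynamics}

For $j\in J$ put
$$
\alpha_j=\lb u,g_j\rb,\qquad\beta_j=\lb q,g_j\rb,\qquad
z_j=\tfrac12(\alpha_j-i\beta_j/\mu_j),
$$
and define
$$
u_d=\sum_J\alpha_j\vp_j,\qquad w=u-u_d,\qquad \tw=q-\sum_J\beta_j\vp_j .
$$
Then $\lb w,g_j\rb=0$ for $j\in J_0$. The function $w$ need not be in $L^2$, but
$\|w\|_{L^\infty}+\|w'\|\ls\de$.

\subsection{Weights and negligible terms}

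Given $x_0,t_0\in\R$ and a large $R$, let
\begin{equation}\label{chi}
\chi(x,t)=\Big(1-\frac{|t-t_0|}{R^2}\Big)_+\sech\frac{x-x_0}R,\qquad
\tau(t)=R^{-2}\,{\bf 1}_{\{|t-t_0|\le R^2\}} .
\end{equation}
Note that $\int\tau\,dt=2$. All constants below are independent of $x_0$, $t_0$,
$R$ and the solution. Put
$$
X=\chi(x+y(t),t),\qquad\theta=\chi(y(t),t),\qquad
Z=\frac{\sech((x+y-x_0)/R)}{\sech((y-x_0)/R)} .
$$
Then $X=\theta Z$, $e^{-|x|/R}\le Z\le e^{|x|/R}$, and
\begin{equation}\label{wt}
\begin{gathered}
X\le R^2\tau,\qquad |X'|\le X/R,\qquad |X''|\ls\tau,\\
|\dot X-\dot yX'|\le\tau,\qquad |\dot\theta|\le\theta|\dot y|/R+\tau .
\end{gathered}
\end{equation}
We measure the perturbation by
\begin{gather*}
k_0^2=\dot y^2+\int Zw'^2dx,\qquad
k^2=k_0^2+|z|^4+\|\rho\tw\|^2+\int Z(S\tw')^2dx,\\
\nu=|z|+|\dot y|+\|\rho w\|_{H^1}+\|\rho\tw\| .
\end{gather*}
Since $\lb w,s'\rb=0$ and $\int s'\ne0$, we have $|w(0)|\ls k_0$. Consequently
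\begin{equation}\label{sizes}
\|\rho w\|_{H^1}\ls k_0,\qquad \nu\ls\de,\qquad\nu^2\ls|z|^2+\de k\ls k .
\end{equation}

\begin{definition}
A quantity $\mathcal F(t)$ is negligible, written $\mathcal F\approx0$, if for every
$\ve>0$ there is $C_\ve$ such that
$$
\Big|\int\mathcal F\,dt\Big|\le\ve\int\theta k^2dt+C_\ve
\qquad\mbox{whenever}\quad\de\le1/C_\ve,\ \ R\ge C_\ve .
$$
\end{definition}

Terms of size $O(\tau)$, $O(\de\theta k^2)$ or $O(\theta k/R)$ are negligible; for
the last use $\theta/R^2\le\tau$. Integration by parts and \eqref{wt} then give
\begin{equation}\label{td}
\theta\,\dot{\mathcal A}\approx0\qquad\mbox{for every uniformly bounded, locally
Lipschitz }\mathcal A(t).
\end{equation}

\subsection{Leading terms}

We say that a quantity is {\it of quadratic type} if it equals a fixed quadratic
form in $(z,\bar z)$ plus $O(\nu k)$. It is {\it of cubic type} if it equals a fixed
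cubic form plus $O(\nu^2k)$. Quantities of quadratic type are $O(k)$.

Let $h$ be localized, and insert $u=u_d+w$ into Taylor's formula. We find that
$\lb\mathcal N,h\rb$ is of quadratic type, with leading part
$\frac12\lb U'''(s)u_d^2,h\rb$. Likewise, the integral of $h$ against a smooth
function of $(s,u)$ vanishing to third order in $u$ is of cubic type. The pairings
$\lb u,h\rb$ and $\lb q,h\rb$ are linear forms in $(z,\bar z)$ up to
$O(\min(\nu,k))$. So their products with quantities of quadratic type are of cubic type.

\begin{lemma}\label{eqs}
The acceleration $\ddot y$ is of quadratic type. For $j\in J$,
\begin{equation}\label{ab}
\dot\alpha_j=\beta_j+O(\nu k),\qquad
\dot\beta_j=-\mu_j^2\alpha_j-r_j+\mbox{\rm(quadratic type)},
\end{equation}
where $r_j=\lb w,Hg_j\rb$ vanishes unless $j=*$. In particular
$\dot z_j=i\mu_jz_j+O(k)$. Moreover, with coefficients depending only on $t$,
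\begin{equation}\label{ww}
\begin{aligned}
\partial_tw&=\tw+\dot yu'+\textstyle\sum_JO(\de k)\vp_j,\\
\partial_t\tw&=-Hw-\mathcal N+\dot yq'-\dot y^2s''+\textstyle\sum_{J_0}O(k)\vp_j .
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Differentiating $\lb u,s'\rb=0$ twice and using \eqref{uq}, we get
$$
(M-\lb u,s''\rb)\ddot y=\lb\mathcal N,s'\rb+2\dot y\lb q,s''\rb+\dot y^2\lb u',s''\rb .
$$
This proves the first claim. Pairing \eqref{uq} with $g_j$ gives \eqref{ab}.
Subtracting the discrete components from \eqref{uq} gives \eqref{ww}.
\end{proof}

\section{Poincar\'e normal forms}

\subsection{Normal form at the vacua}

Fix a smooth $\eta$ with $0\le\eta\le1$, $\eta(x)=0$ for $x\le-1$, and
$\eta(x)+\eta(-x)=1$. Put
$$
G_\pm(f)=\tfrac12fU'(a_\pm+f)-U(a_\pm+f).
$$
The next proposition is the only place where U2 is used. It is proved in Appendix B.
The proof uses only the listed hypotheses, the properties of the weight $X$, and
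$|\dot y|\ls\min(\de,k)$.

\begin{pro}\label{half}
Let $\sigma_+\ge0$. Let $(f,\tilde f)$, defined for $x>-2$ and $|t-t_0|\le R^2$, be
a finite energy solution of
\begin{equation}\label{ff}
\partial_tf=\tilde f+\dot yf'+h_1,\qquad
\partial_t\tilde f=f''-U'(a_++f)+\dot y\tilde f'+h_2 .
\end{equation}
Put $P=S\tilde f$ for $x>-1$, and assume that
$$
\|f\|_{L^2}+\|f\|_{L^\infty}+\|P\|_{H^1}\ls\de,\qquad
|h_1|\ls\de ke^{-2\kappa x},\qquad|h_2|\ls ke^{-2\kappa x}.
$$
Let $K_1=\tau+\int_{-2}^\infty Xf'^2dx$ and
$K_2=K_1+\theta k^2+\int_{-1}^\infty XP'^2dx$. Then
\begin{gather}
\sup_{x>-2}Xf^4+\sup_{x>-1}XP^4\ls\de^2K_2,\label{ha}\\
\iint X\eta\,G_+(f)\,dx\,dt\ge-C\de\int K_2\,dt,\label{hb}\\
\iint X\eta\,P'^2dx\,dt\ls\int\big(\sqrt{K_1K_2}+\de K_2\big)dt .\label{hc}
\end{gather}
\end{pro}

We apply it to
$$
f_+=w+\ell_+\alpha_*=u-\sum_J\alpha_j\vp_j^+,\qquad
\tilde f_+=\tw+\ell_+\beta_*=q-\sum_J\beta_j\vp_j^+ .
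$$
Here $\vp_*^+=\vp_*-\ell_+$, and $\vp_j^+=\vp_j$ for $j\ne*$. These functions decay
on $x>-2$, so $(f_+,\tilde f_+)$ has size $O(\de)$ in $H^1\times L^2$ there. Let
$\mathcal N_+(f)=U'(a_++f)-m_+^2f$. Since $\ell_+m_+^2=\ell_+m^2$, the system
\eqref{ff} holds with
\begin{align*}
h_1={}&\dot yu_d'-\textstyle\sum(\dot\alpha_j-\beta_j)\vp_j^+,\\
h_2={}&(m_+^2-V)w+\mathcal N_+(f_+)-\mathcal N(x,u)+\ddot ys'-\dot y^2s''\\
&+\textstyle\sum\big(\dot y\beta_j\vp_j'-(\dot\beta_j+\mu_j^2\alpha_j)\vp_j^+\big).
\end{align*}
The bounds on $h_1,h_2$ follow from \eqref{sizes} and Lemma \ref{eqs}. Since
$f_+'=w'$ and $P'=S\tw'$,
\begin{equation}\label{KK}
K_1\le\theta k_0^2+\tau,\qquad K_2\ls\theta k^2+\tau .
\end{equation}
By reflection, the same holds for $f_-=w+\ell_-\alpha_*$ on $x<2$.

\subsection{Normal form for $z$}

\begin{lemma}\label{z4}
We have $\theta|z|^4\approx0$.
\end{lemma}
\begin{proof}
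{\it Step i) The resonance.} Suppose, say, that $\ell_+\ne0$. Then
$$
\ell_+\alpha_*=f_+(0)-w(0),\qquad\ell_+\beta_*=P(0)-S\tw(0),
$$
and $|w(0)|+|S\tw(0)|\ls\min(\de,k)$. By \eqref{ha},
$\theta|z_*|^4\ls\de^2(\theta k^2+\tau)$, which is negligible.

{\it Step ii) The internal modes.} Fix $j\in\{1,\dots,N\}$. By descending induction,
assume that $\theta|z_i|^4\approx0$ whenever $\mu_i>\mu_j$. Let
$\Upsilon=\zeta_B\Upsilon_j$, where $B$ is large and $R\ge B$. For any $h$,
$$
\lb h,(H-4\mu_j^2)\Upsilon\rb=\lb h,\zeta_B''\Upsilon_j\rb+2\lb h',\zeta_B'\Upsilon_j\rb .
$$
For $h=w$ this is $O(B^{-1/2}k)$, because $|w|\ls B^{1/2}k$ on $[-2B,2B]$. For
$h=\vp_i$ it gives $\lb\vp_i,\Upsilon\rb=O(B^{-1/2})$, because $\mu_i<2\mu_j$. Hence
$$
\mathcal A=\lb\tw,\Upsilon\rb+2i\mu_j\lb w,\Upsilon\rb=O_B(\min(\de,k))
$$
satisfies, by \eqref{ww},
$$
\dot{\mathcal A}=2i\mu_j\mathcal A-\tfrac12\sum_{i,l\in J}\Gamma_{il}\alpha_i\alpha_l
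+O(B^{-1/2}k)+O_B(\de k),
$$
where $\Gamma_{il}=\lb U'''(s)\vp_i\vp_l,\Upsilon\rb$. Therefore
\begin{equation}\label{Az}
\frac d{dt}(\mathcal A\bar z_j^2)=-\tfrac12\bar z_j^2\sum\Gamma_{il}\alpha_i\alpha_l
+O(B^{-1/2}k^2)+O_B(\de k^2).
\end{equation}
Insert $\alpha_i=z_i+\bar z_i$. A quartic monomial in $(z,\bar z)$ with nonzero
frequency is a multiple of its own time derivative, up to $O(|z|^3k)=O(\de k^2)$. So
its product with $\theta$ is negligible by \eqref{td}.

By \eqref{freq}, the monomials of zero frequency in \eqref{Az} are
$\bar z_j^2z_iz_l$ with $\mu_i+\mu_l=2\mu_j$. Here $(i,l)\ne(*,*)$, so $\Gamma_{il}$
is bounded uniformly in $B$. If $(i,l)\ne(j,j)$, one of $\mu_i,\mu_l$ exceeds
$\mu_j$. Such a term, multiplied by $\theta$, is negligible by Young's inequality and
the induction hypothesis. The remaining term is $\Gamma_{jj}|z_j|^4$, and
$\Gamma_{jj}$ tends to the nonzero number \eqref{FGR} as $B\to\infty$.

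Now multiply \eqref{Az} by $\theta$ and integrate, using \eqref{td} on the left.
Choosing first $B$ large and then $\de$ small, we obtain $\theta|z_j|^4\approx0$.
\end{proof}

\begin{lemma}\label{cub}
If $\mathcal F$ is of cubic type, then $\theta\mathcal F\approx0$.
\end{lemma}
\begin{proof}
We have $\theta\nu^2k\ls\theta|z|^2k+\de\theta k^2$, which is negligible by Lemma
\ref{z4}. By \eqref{freq}, no sum $\pm\mu_i\pm\mu_j\pm\mu_l$ vanishes. So every cubic
monomial is a multiple of its time derivative up to $O(|z|^2k)$, and \eqref{td} applies.
\end{proof}

\subsection{The continuous component}

\begin{lemma}\label{wloc}
We have $\theta\|\rho w\|^2\approx0$.
\end{lemma}
\begin{proof}
Given $\ve$, take $B$ from Proposition \ref{obs} and let $R\ge B$. Modulo the span
of the $\vp_j$, the system \eqref{ww} reads $\partial_tw=\tw+F_1$,
$\partial_t\tw=-Hw+F_2$, where
$$
\|F_1\|_{L^2(-B,B)}+\|F_2\|_{H^{-1}(-B,B)}\le C_B\min(1,|z|^2+\de k).
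$$
Let $\vartheta=\big(\theta+R^{-2}\zeta^2((t-t_0)/R^2)\big)^{1/2}$. By \eqref{wt},
$|\dot\vartheta|\ls1/R$, and hence
$\int(\dot\vartheta^2+\vartheta^2-\theta)\,dt\ls1$. Modulo the same span,
$$
(\partial_t^2+H)(\vartheta w)=\partial_t(\vartheta F_1+\dot\vartheta w)
+\vartheta F_2+\dot\vartheta\tw .
$$
Take the Fourier transform in $t$, apply Proposition \ref{obs} at each frequency,
and use Plancherel's theorem. Since $e^{-2|x|/B}\le Z$, we get
$$
\int\theta\|\rho w\|^2dt\le2\ve^2\int\theta k^2dt
+C_B\int\theta(|z|^4+\de^2k^2)\,dt+C_B .
$$
Lemma \ref{z4} finishes the proof.
\end{proof}

\begin{lemma}\label{kk0}
For small $\de$ and large $R$ we have $\int\theta k^2dt\ls\int\theta k_0^2dt+1$.
\end{lemma}
\begin{proof}
By \eqref{ww} and \eqref{sizes},
$\frac d{dt}\lb\rho^2w,\tw\rb=\|\rho\tw\|^2+O(k_0k+\de k^2)$. With \eqref{td}, this
bounds $\int\theta\|\rho\tw\|^2dt$ by $C\int\theta k_0k\,dt$ up to negligible terms.
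The integral of $X(S\tw')^2$ is bounded by \eqref{hc} for $f_+$ and $f_-$, together
with \eqref{KK}. The term $\theta|z|^4$ is negligible. Add these bounds and use
Young's inequality.
\end{proof}

\section{Pressure estimates}

\subsection{Estimate near the kink}

\begin{pro}\label{press}
Let U1--U3 hold. There are $\de_1,c_1,C>0$ such that, for every solution with
$E\le M+\de_1^2$, all $x_0,t_0$, and all $R\ge C$,
\begin{equation}\label{P1}
\iint\chi T\,dx\,dt\ge c_1\int\theta k^2dt-C .
\end{equation}
\end{pro}

\begin{proof}
For a function $\Psi(x)$ put $D_\Psi=\Psi\partial_x+\frac12\Psi'$ and
$$
\cB_\Psi(f,g)=\int\Big(\Psi'f'g'-\tfrac14\Psi'''fg-\tfrac12\Psi V'fg\Big)dx
=\tfrac12\lb[H,D_\Psi]f,g\rb .
$$

{\it Step i) The virial identity.} At the point $x+y(t)$,
$$
T=\tfrac12(q-\dot ys')^2+s'u'-s''u+\tfrac12u'^2-\tfrac12Vu^2-F .
$$
Let $\Phi(x,t)=\int_0^xX$. Since $H(\Phi s')=-2Xs''-X's'$, the terms linear in $u$
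give $\int X(s'u'-s''u)\,dx=\lb H(\Phi s'),u\rb$. By \eqref{uq} and \eqref{wt},
\begin{align*}
\frac d{dt}\,\frac12\int Xuq={}&\frac12\int X(q^2-u'^2-Vu^2-u\mathcal N)
+\frac12\lb Xu,\ddot ys'-\dot y^2s''\rb+O(\tau),\\
\frac d{dt}\lb\Phi s',q\rb={}&-\lb H(\Phi s'),u\rb-\lb\Phi s',\mathcal N\rb
-\dot y\lb(\Phi s')',q\rb+\ddot y\lb\Phi s',s'\rb\\
&+\frac{\dot y^2}2\int Xs'^2+O(\tau+\theta k/R).
\end{align*}
Both left-hand sides have zero integral in $t$. With $G(x,u)=\frac12u\mathcal N-F$,
we obtain
\begin{align*}
\int XT\approx{}&\int X(u'^2+G)+\dot y^2\int Xs'^2-\lb\Phi s',\mathcal N\rb
+\ddot y\lb\Phi s',s'\rb\\
&-\dot y\lb Xs'+(\Phi s')',q\rb-\tfrac12\lb Xu,\ddot ys'-\dot y^2s''\rb .
\end{align*}
All terms on the right except the first contain a localized factor and are
$O(\theta k)$. In them we may replace $X$ by $\theta$ and $\Phi$ by $\theta x$, at
the negligible cost $O(\theta k/R)$. In the same way,
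$\int(X-\theta)(u'^2-w'^2)=O(\theta\nu^2/R)\approx0$.

We treat the resulting terms by \eqref{td} and Lemma \ref{cub}. First,
$\theta\ddot y\approx0$. Next, for localized $h$,
$$
\dot y\lb h,q\rb=\frac d{dt}\big(\dot y\lb h,u\rb\big)-\ddot y\lb h,u\rb
-\dot y^2\lb h,u'\rb,
$$
and the last two terms are of cubic type. So is $\lb u,\ddot ys'-\dot y^2s''\rb$.
Finally, $\lb xs',\mathcal N\rb-\frac12\int xV'u^2$ is of cubic type. Thus
\begin{equation}\label{S1}
\int XT\approx M\theta\dot y^2+\int(X-\theta)w'^2+\theta\cB_x(u,u)+\int XG .
\end{equation}

{\it Step ii) A bounded correction of the multiplier.} Let $\Omega$ be a fixed
function with $\Omega'\in C_0^\infty$. By \eqref{uq},
$$
\frac d{dt}\lb D_\Omega u,q\rb+\cB_\Omega(u,u)=-\lb D_\Omega u,\mathcal N\rb
-\dot y\lb\Omega'u'+\tfrac12\Omega''u,q\rb+\lb D_\Omega u,\ddot ys'-\dot y^2s''\rb .
$$
Here $\lb D_\Omega u,\mathcal N\rb=\int(\Omega'G-\Omega F_x)$, where
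$F_x=s'\cdot(\mathcal N-\frac12U'''(s)u^2)$ is the partial derivative of $F(x,u)$.
So the right-hand side is of cubic type. As $\lb D_\Omega u,q\rb$ is bounded,
$\theta\cB_\Omega(u,u)\approx0$. We may therefore replace $\cB_x$ in \eqref{S1} by
$\cB:=\cB_{x+\Omega}$.

Put $D=D_{x+\Omega}$ and $p_j=D\vp_j-\frac12\vp_j$ for $j\in J$. All the $p_j$ are
localized, {\it including} $p_*$. Let $n_{jl}=\lb p_j,\vp_l\rb$. Then
$$
n_{**}=\int x\vp_*\vp_*'\,dx
+\tfrac12\big(\Omega(+\infty)\ell_+^2-\Omega(-\infty)\ell_-^2\big).
$$
Since $(\ell_+,\ell_-)\ne0$, we can choose $\Omega$ so that $n_{**}=0$. After
dilating $\Omega$ we also have $|\Omega'|\le1/4$. For $l\ne*$, the antisymmetry of
$D$ and $\lb\vp_*,\vp_l\rb=0$ give $n_{*l}+n_{l*}=0$. Hence
\begin{equation}\label{anti}
n_{*l}+n_{l*}=0\qquad\mbox{for all }l\in J .
\end{equation}
If there is no resonance, take $\Omega=0$.

{\it Step iii) The quadratic terms.} We have $[H,D]\vp_j=(H-\mu_j^2)p_j$. Therefore
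\begin{align*}
\cB(u,u)-\cB(w,w)&=2\cB(u_d,u)-\cB(u_d,u_d)\\
&=\sum_j\alpha_j\lb(H-\mu_j^2)p_j,u\rb
-\tfrac12\sum_{j,l}n_{jl}(\mu_l^2-\mu_j^2)\alpha_j\alpha_l .
\end{align*}
By \eqref{uq} and \eqref{ab}, up to terms of cubic type,
\begin{align*}
\frac d{dt}\big(\alpha_j\lb q,p_j\rb-\beta_j\lb u,p_j\rb\big)
&=-\alpha_j\lb(H-\mu_j^2)p_j,u\rb+r_j\lb u,p_j\rb,\\
\frac d{dt}(\alpha_j\beta_l-\beta_j\alpha_l)
&=-(\mu_l^2-\mu_j^2)\alpha_j\alpha_l+r_j\alpha_l-\alpha_jr_l .
\end{align*}
Also $r_j\lb u,p_j\rb=r_j\sum_ln_{jl}\alpha_l+O(\|\rho w\|^2)$. Using \eqref{td} and
Lemmas \ref{cub} and \ref{wloc}, we get
$$
\theta\big(\cB(u,u)-\cB(w,w)\big)\approx
\frac\theta2\sum_{j,l}(n_{jl}+n_{lj})\,r_j\alpha_l=0 .
$$
The sum vanishes by \eqref{anti}, because $r_j=0$ for $j\ne*$. Lemma \ref{wloc} also
gives $\theta\cB(w,w)\approx\theta\int(1+\Omega')w'^2$. Thus
\begin{equation}\label{S3}
\int XT\approx M\theta\dot y^2+\int(X+\theta\Omega')w'^2+\int XG .
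\end{equation}
For large $R$ we have $X+\theta\Omega'\ge X/2$.

{\it Step iv) The nonlinear terms.} Consider
$$
\mathcal R=G(x,u)-\eta(x)G_+(f_+)-\eta(-x)G_-(f_-).
$$
It vanishes to third order in $(\alpha,w)$. Its coefficients decay exponentially,
since $s-a_\pm$ and $u-f_\pm$ do so on the respective half-lines. Hence
$\int\mathcal R$ is of cubic type, and
$\int X\mathcal R=\theta\int\mathcal R+O(\theta k/R)\approx0$. By \eqref{hb} and
\eqref{KK}, the integral $\iint XG$ is nonnegative up to negligible terms. So
\eqref{S3} yields
$$
\iint\chi T\ge\min(M,\tfrac12)\int\theta k_0^2dt-\ve\int\theta k^2dt-C_\ve .
$$
Apply Lemma \ref{kk0} and fix $\ve$ small.
\end{proof}

\subsection{Estimate away from the kink}

In a fast frame the energy is no longer close to $M$, so Proposition \ref{press} does
not apply. The following substitute holds for a fixed small $\de$, independent of $c$.

\begin{pro}\label{far}
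For $|c|<1$ there is $C_c$, depending on $c$ and $\de$, with the following property.
Let $R\ge C_c$. Suppose that the segment $\{x=x_0,\ |t-t_0|\le R^2\}$ of frame $c$
lies, in the original frame, at horizontal distance at least $C_cR^{3/2}$ from the
curve $x=y(t)$. Then, in frame $c$,
\begin{equation}\label{P2}
\iint\chi T\,dx\,dt\ge\frac12\iint_{|x-x_0|\le R}\chi\psi'^2dx\,dt-C_c .
\end{equation}
\end{pro}
\begin{proof}
Suppose that the segment lies to the right of the kink. Translate frame $c$ so that
$x_0=R^{3/2}$. Put $f=\psi-a_+$ for $x>-2$ and $|t-t_0|\le R^2+1$.

In the original frame, each half-line $\{x>-2\}\times\{t\}$ is spacelike and starts far
to the right of the kink. So $|f|\ls\de$ on it. The flux of the original energy
through this half-line equals the energy on the horizontal half-line with the same
endpoint, which is $O(\de^2)$. The flux density is $e-cp\ge U(\psi)\gtrsim f^2$.
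Hence $\|f\|_{L^2}\ls\de$, uniformly in $c$.

By the equation, $\|Sf\|_{H^1}+\|\partial_t^2Sf\|_{H^1}\ls\de$. Interpolation in $t$
gives $\|P\|_{H^1}\ls\de$ for $P=S\dot f$. Thus Proposition \ref{half} applies with
$X=\chi$ and $y=k=h_1=h_2=0$.

For $x\le1$ we have $\chi\ls\tau$, so this region contributes $O_c(1)$ to all our
integrals. In particular, \eqref{hc} gives
$\int K_2\,dt\ls\iint\chi\eta f'^2+C_c$. Differentiating
$\frac12\int\chi\eta f\dot f\,dx$ in $t$, we find
$$
\iint\chi T=\iint\chi\eta\big(f'^2+G_+(f)\big)+O_c(1).
$$
Now \eqref{P2} follows from \eqref{hb}.
\end{proof}

\section{Soliton asymptotics}

Fix $c_0\in(0,1/2)$, and then $\de$, so small that the energy is at most
$M+\de_1^2$ in every frame $c$ with $|c|\le c_0$, and $|\dot y|\le c_0/2$ in the
original frame. Constants may now depend on the velocity $c$.

\subsection{The Airy potential}

By the conservation laws there is a Lipschitz function $A(x,t)$ with
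\begin{equation}\label{airy}
A'=-\int_x^\infty e,\qquad\dot A=\int_x^\infty p .
\end{equation}
Then $A''=e$, $\dot A'=-p$ and $\ddot A=T$. Thus the Hessian of $A$ is
$$
d\psi\otimes d\psi-\big(\tfrac12(\dot\psi^2-\psi'^2)+U\big)(dt^2-dx^2).
$$
This tensor is Lorentz covariant, so $\ddot A=T$ in every frame. Integrate twice by
parts in $t$ and use the Lipschitz bound in $x$. In every frame we get
\begin{equation}\label{sd}
A(x_0,t_0+R^2)+A(x_0,t_0-R^2)-2A(x_0,t_0)=\frac R\pi\Big(\iint\chi T+O(1)\Big).
\end{equation}
Call a continuous function $g$ on an interval {\it almost convex} if
$$
g(t+h)+g(t-h)-2g(t)\ge-C\sqrt h
$$
whenever $t\pm h$ lie in the interval. Consider a segment of velocity $c$ and duration
$L$, parametrized by the original time. By \eqref{P1}, \eqref{P2} and \eqref{sd},
{\it the restriction of $A$ to the segment is almost convex, with $C=C(c)$, if
$|c|\le c_0$ or if its distance from the kink is at least $C_cL^{3/4}$.} For bounded
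$h$ this follows from the Lipschitz bound.

\begin{lemma}\label{ac}
Let $g$ be almost convex on an interval $I$ of length $L$. Then $g$ exceeds its chord
by at most $C\sqrt L$. Let $\lambda$, $\lambda_-$, $\lambda_+$ be the mean slopes of
$g$ on $I$ and on its first and last subintervals of length $h\le L$. Then
$$
\lambda_--C'h^{-1/2}\le\lambda\le\lambda_++C'h^{-1/2}.
$$
\end{lemma}
\begin{proof}
Subtract the chord. Apply almost convexity at a point of maximum, with step equal to
its distance from the nearer endpoint. This gives the first claim. It implies the
second for $h\ge L/2$. For smaller $h$, sum over the lengths $h,2h,4h,\dots,L$.
\end{proof}

\begin{lemma}\label{vel}
For every $|c|<1$ the limit $A_\infty(c)=\lim_{t\to\infty}A(ct,t)/t$ exists. The
limit $v_+=\lim_{t\to\infty}y(t)/t$ also exists.
\end{lemma}
\begin{proof}
For large $L$, the function $g(t)=A(ct,t)$ is almost convex on $[L^{4/5},L]$. Indeed,
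if $|c|>c_0$, the distance from the kink is $\gtrsim L^{4/5}$. By the chord estimate,
$$
g(t)/t\le g(L)/L+Ct^{-1/5},\qquad L/2\le t\le L .
$$
Summation over dyadic scales extends this to all $L\ge t$, with a larger constant.
Hence the bounded function $g(t)/t$ converges.

The second derivative of $A(ct,t)/t$ in $c$ is the measure $t\,e(ct,t)\,dc$, of mass at
most $M+\de^2$. So these measures converge weakly on $(-1,1)$. At each time, energy at
least $2M/3$ lies within a fixed distance of $y(t)$. Every limit point of $y(t)/t$ is
therefore an atom of mass at least $2M/3$ of the limit measure. There is only one
such atom.
\end{proof}

\subsection{Decay in timelike directions}

Let $t_n\to\infty$ and $x_n/t_n\to c\in(-1,1)$. In this subsection we work in frame $c$
with origin at the point $(x_n,t_n)$, and take $x_0=t_0=0$ in \eqref{chi}. The
dependence on $n$ is suppressed.

\begin{lemma}\label{up}
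For every $R\ge1$ we have $\limsup_n\iint\chi T\le C$, where $C$ does not depend on $R$.
\end{lemma}
\begin{proof}
In the original coordinates let $g_n(t)=A(x_n+c(t-t_n),t)$. For large $n$ this function
is almost convex on $[t_n/2,2t_n]$, and it equals $tA_\infty(c)+o(t_n)$ there. So its
mean slopes on $[t_n/2,t_n]$ and $[t_n,2t_n]$ have the same limit. By Lemma \ref{ac},
$$
g_n(t_n+h)+g_n(t_n-h)-2g_n(t_n)\le2C'\sqrt h+o(1).
$$
Now use \eqref{sd}.
\end{proof}

If $|c|\le c_0$, the kink has a position $y(t)$ in the present frame. After passing to
a subsequence we are in one of two cases.
\medskip\\
{\it Case I:} $|c|\le c_0$, and $y(0)$ is bounded in $n$. Put $d_*=d$.\\
{\it Case II:} $|c|>c_0$, or $|y(0)|\to\infty$. Put $d_*=e$.

\begin{pro}\label{liou}
In both cases $\int_{-L}^Ld_*(x,0)\,dx\to0$ as $n\to\infty$, for every $L$.
\end{pro}
\begin{proof}
Suppose that the integral is at least $\ve_0>0$ along a subsequence. Take $R$ large,
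and then $n$ large depending on $R$. No constant below depends on $R$. Let
$f=\psi-s(x-y(t))$ in Case I. In Case II let $f=\psi-a_\pm$, with the nearby vacuum.

{\it Step i)} We claim that there are $\lambda_0>0$ and a function $k(t)$ on
$|t|\le\lambda_0R^2$ such that
\begin{equation}\label{L1}
\int k^2dt\le C,\qquad\sup_{|x|\le R}f^2+\int_{|x|\le R}f'^2dx\ls k+R^{-1}.
\end{equation}
In Case II take $\lambda_0=1/2$ and $k^2=\int_{|x|\le R}\psi'^2dx$. The first bound
follows from Lemma \ref{up} and \eqref{P2} if $|c|>c_0$. If $|c|\le c_0$ it follows
from \eqref{P1}, because $\psi'$ and the translate of $w'$ differ by $o(1)$ on the box.
The second bound is the Gagliardo--Nirenberg inequality on $[-R,R]$.

In Case I take $k$ from Section 4. By Lemma \ref{up} and \eqref{P1},
$\int\theta k^2dt\le C$. For $|t|\le R^2/2$ we have $\theta\ge1/4$ as long as
$|y|\le R$. Since $|\dot y|\le k$, a continuity argument gives
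\begin{equation}\label{drift}
|y(t)|\le C(1+|t|^{1/2})\le R,\qquad|t|\le\lambda_0R^2,
\end{equation}
for some small $\lambda_0$. Hence $\int k^2dt\le C$ and $k\ls\de$ on this interval. The
second bound in \eqref{L1} follows from \eqref{ha} and $|z|^2\le k$.

{\it Step ii)} Let $\lambda\le\lambda_0$ be small, $r_0\le r\le R/2$ with $r_0\ge L$
large, and $|t|\le\lambda r^2$. In Case I, \eqref{drift} keeps the kink in $|x|\le r/2$.
In both cases, therefore,
$$
\Big|\frac d{dt}\int\zeta_re\,dx\Big|=\Big|\int\zeta_r'p\,dx\Big|
\ls r^{-1}(k+e^{-\kappa r}).
$$
In Case I, \eqref{bog} and $\Sigma(\psi)-\Sigma(a_\pm)=O((\psi-a_\pm)^2)$ give
$\int\zeta_rd=\int\zeta_re-M+O(1/r)$. By \eqref{L1}, $\int\zeta_rd_*$ thus changes by
$O(\sqrt\lambda+1/r)$ over our time interval. We fix $\lambda$ and $r_0$ so that
\begin{equation}\label{L2}
\int\zeta_rd_*\,dx\ge\ve_0/2,\qquad|t|\le\lambda r^2 .
\end{equation}

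{\it Step iii)} We have $d_*\ls\dot\psi^2+f'^2+f^2$. By \eqref{L1} and the equation,
\begin{gather*}
\int\zeta_r(f'^2+f^2)\,dx\ls r(k+R^{-1}),\\
\frac d{dt}\int\zeta_rf\dot\psi\,dx=\int\zeta_r\dot\psi^2dx+O\big(r(k+R^{-1})\big).
\end{gather*}
The integral $\int\zeta_rf\dot\psi\,dx$ is bounded. Integrating \eqref{L2} over
$I_r=[\lambda r^2/4,\lambda r^2]$, we obtain
$$
\ve_0\lambda r^2\ls1+\sqrt\lambda\,r^2\Big(\int_{I_r}k^2dt\Big)^{1/2}+\lambda r^3/R .
$$
Hence $\int_{I_r}k^2dt\gtrsim\ve_0^2\lambda$ for $r_1\le r\le\ve_1R$, where $r_1$ and
$\ve_1>0$ do not depend on $R$. For dyadic $r$ the intervals $I_r$ do not overlap, and
their number tends to infinity with $R$. This contradicts \eqref{L1}.
\end{proof}

\subsection{Decay near the light cone}

We return to the original frame.

\begin{lemma}\label{null}
If $t_n\to\infty$ and $\liminf x_n/t_n\ge1$, then $\psi(x_n,t_n)\to a_+$.
\end{lemma}
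\begin{proof}
Suppose not. The function $\psi$ is close to $a_+$ near $x_n$ and is uniformly H\"older
continuous in $x$. So, along a subsequence,
$$
\int_{x_n-1}^{x_n+1}(e-p)(x,t_n)\,dx\ge\int_{x_n-1}^{x_n+1}U(\psi)\,dx\ge\ve_0>0 .
$$
Choose $c\in(c_0,1)$ with $(1-c)E\le\ve_0/2$. Fix $h$, and put
$$
X_n(t)=x_n-h-1+c(t-t_n),\qquad g_n(t)=A(X_n(t),t).
$$
For large $n$, $g_n$ is almost convex on $[t_n/2,t_n]$. By \eqref{airy},
$$
\dot g_n=\int_{X_n}^\infty(p-ce)\,dx
=-\int_{X_n}^\infty(e-p)\,dx+(1-c)\int_{X_n}^\infty e\,dx .
$$
On $[t_n/2,t_n/2+h]$ we have $X_n(t)-t\to\infty$. By the finite speed of propagation of
$e$, it follows that $\dot g_n\to0$ there. On $[t_n-h,t_n]$, the finite speed of
propagation of $e-p$ gives $\dot g_n\le-\ve_0/2$. Lemma \ref{ac} now yields
$\ve_0/2\le2C'h^{-1/2}$, which is false for large $h$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $t_n\to\infty$ and $x_n=y(t_n)$. By Lemma \ref{vel}, $x_n/t_n\to v_+$, and
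$|v_+|\le c_0/2$. Since $\psi(x_n,t_n)$ is close to $s(0)$, we are in Case I. By
Proposition \ref{liou} and the finite speed of propagation, the density $d$ of frame
$v_+$ tends to zero in $L^1$ also on the segments $\{t=t_n,\ |x-x_n|\le L\}$. In the
original coordinates this means that, as $t\to\infty$,
\begin{equation}\label{fin}
\dot\psi+v_+\psi'\to0,\qquad\psi'-\gamma_+b(\psi)\to0\qquad
\mbox{in }L^2(y(t)-L,y(t)+L).
\end{equation}
The family $\psi(\cdot+y(t),t)$ is precompact for locally uniform convergence. By
\eqref{fin}, every limit as $t\to\infty$ has the form $s(\gamma_+(x-x_+))$. The
condition $\lb u,s'\rb=0$ determines $x_+$ uniquely, since $s'>0$. Put $\xi_+=y+x_+$.
Then \eqref{loc} holds, and the convergence in \eqref{unif} is locally uniform.
Differentiation of $\lb u,s'\rb=0$ gives
$\lb\dot\psi+\dot y\psi',s'(\cdot-y)\rb=0$. With \eqref{fin} this shows that
$\dot y\to v_+$.

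It remains to prove that $\psi(x_n,t_n)\to a_+$ whenever $t_n\to\infty$ and
$x_n-y(t_n)\to+\infty$; the other side is symmetric. We may assume that $x_n/t_n$ tends
to some $c\in[v_+,\infty]$. If $c\ge1$, Lemma \ref{null} applies. If $c<1$, Case I
cannot occur, because $\psi$ is close to $a_+$ at every bounded distance from
$(x_n,t_n)$. So we are in Case II, and Proposition \ref{liou} gives
$\psi(x_n,t_n)\to a_+$. This proves \eqref{unif}.\qed

\appendix

\section{Proof of Proposition \ref{obs}}

Suppose that the estimate fails for some $\ve$ and every $B=n$. Then there are
$\omega_n$, $c_j^n$ and $w_n$ with $\|\rho w_n\|=1$, $\|e^{-|x|/n}w_n'\|\le1/\ve$, and
\begin{equation}\label{An}
(1+\omega_n^2)^{-1}\Big((H-\omega_n^2)w_n-\sum c_j^n\vp_j\Big)\to0
\quad\mbox{in }H^{-1}_{\rm loc}.
\end{equation}
We have $|w_n(x)|\ls1+|x|^{1/2}e^{|x|/n}$. So a subsequence converges, weakly in
$H^1_{\rm loc}$ and strongly in the norm $\|\rho\,\cdot\|$, to a function $w$ with
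$$
\|\rho w\|=1,\qquad w'\in L^2,\qquad\lb w,g_j\rb=0\quad(j\in J_0).
$$
It suffices to show that $w$ lies in the span of the $\vp_j$, for then $w=0$.

The $\vp_j$ are linearly independent on $(-1,1)$, so $c_j^n/(1+\omega_n^2)$ is bounded.
If $|\omega_n|\to\infty$, the claim follows at once from \eqref{An}. Otherwise we may
pass to the limit and get $(H-\omega^2)w=\sum c_j\vp_j$. Put
$$
f=w-\sum_{\mu_j^2\ne\omega^2}\frac{c_j\vp_j}{\mu_j^2-\omega^2}.
$$
Then $f'\in L^2$ and $|f|\ls1+|x|^{1/2}$. If $\omega^2=\mu_i^2$ for some $i\in J_0$, then
$$
(f\vp_i'-f'\vp_i)'=c_i\vp_i^2 .
$$
The Wronskian on the left lies in $L^2$, also for $i=*$. Since a strictly monotone
function cannot lie in $L^2(\R)$, we get $c_i=0$. Thus $Hf=\omega^2f$ in all cases.

The potential $V$ converges exponentially at $\pm\infty$. By the standard asymptotics of
solutions, $f'\in L^2$ implies that $f=0$ if $\omega^2>m^2$, and that $f$ is bounded if
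$\omega^2\le m^2$. So $f$ is zero, an eigenfunction, or a resonance.\qed

\section{Proof of Proposition \ref{half}}

Put $Y=X\eta$, $Q=Sf$, $\bQ=(Q,P)$ and $D_t=\partial_t-\dot y\partial_x$. Then
$\|\bQ\|_{H^1}\ls\de$. Define
$$
f^\sharp(x)=\sup_{|x'-x|<1}|f(x')|,\qquad f^\flat(x)=\int_{|x'-x|<1}|f'(x')|\,dx' .
$$
The weight $X$ is comparable at points a unit distance apart, so
$\int_{-1}^\infty X(f^\flat)^2\ls K_1$. By \eqref{wt},
\begin{equation}\label{Yw}
|Y'|\ls X/R+\theta{\bf 1}_{[-1,1]},\qquad
|D_tY|\ls\tau+\theta|\dot y|{\bf 1}_{[-1,1]} .
\end{equation}

{\it Step i) Proof of \eqref{ha}.} Let $\Theta_1=\sup Xf^4$. Then
$$
\Theta_1\le\int\big(4X|f|^3|f'|+Xf^4/R\big)
\ls\Theta_1^{1/2}\,\de\,\big(\|X^{1/2}f'\|+\tau^{1/2}\big).
$$
Hence $\Theta_1\ls\de^2K_2$. The same argument applies to $P$. In particular,
$$
\Theta:=\sup_{x>-1}X(f^\sharp+|\bQ|)^4\ls\de^2K_2 .
$$

{\it Step ii) The normal form.} Write
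$U'(a_++Q)=m_+^2Q+c_2Q^2+c_3Q^3+\dots$, so that
$G_+(Q)=c_2Q^3/6+c_3Q^4/4+\dots$. Let $E_0=(P^2+m_+^2Q^2)/2$. We claim that there is a
polynomial $\Lambda(Q,P)$, with terms of degrees $3$, $4$ and $5$, such that
\begin{equation}\label{nf}
P\Lambda_Q-U'(a_++Q)\Lambda_P=G_+(Q)-\frac{\sigma_+}{48m_+^6}E_0^2+O(|\bQ|^6).
\end{equation}
The operator $P\partial_Q-m_+^2Q\partial_P$ is invertible on forms of odd degree. Its
range on quartic forms consists of those with zero mean on the ellipses
$E_0={\rm const}$. So only degree four needs checking. The cubic part of $\Lambda$ is
$$
\Lambda_3=-\frac{c_2}{6m_+^2}Q^2P-\frac{c_2}{9m_+^4}P^3 .
$$
The mean of $c_3Q^4/4+c_2Q^2\partial_P\Lambda_3$ on the ellipse $Q=a\cos t$,
$P=m_+a\sin t$ is
$$
\Big(\frac{3c_3}{32}-\frac{5c_2^2}{48m_+^2}\Big)a^4
=\frac{\sigma_+a^4}{192m_+^2}=\frac{\sigma_+}{48m_+^6}E_0^2,
$$
since $c_2=U'''(a_+)/2$ and $c_3=U''''(a_+)/6$. This proves \eqref{nf}.

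{\it Step iii) Proof of \eqref{hb}.} By \eqref{ff},
$$
D_tQ=P+Sh_1,\qquad D_tP=-U'(a_++Q)+Q''+r+Sh_2,
$$
where $r=\mathcal N_+(Sf)-S\mathcal N_+(f)=O(f^\sharp f^\flat)$. We claim that
\begin{equation}\label{dL}
\frac d{dt}\int Y\Lambda\,dx
=\int Y\Big(G_+(Q)-\frac{\sigma_+}{48m_+^6}E_0^2\Big)dx+O(\de K_2).
\end{equation}
By \eqref{Yw} and Step i), the errors not involving $Q''$ are bounded as follows:
\begin{align*}
\int|D_tY||\bQ|^3&\ls\de\tau+\de\,\theta^{1/2}k\,\Theta^{1/2},&
\int Y|\bQ|^6&\ls\de^2\Theta,\\
\int Y|\bQ|^2\big(|Sh_1|+|Sh_2|\big)&\ls\Theta^{1/2}\theta^{1/2}k,&
\int Y|\bQ|^2|r|&\ls\de\,\Theta^{1/2}K_1^{1/2}.
\end{align*}
Each of these is $O(\de K_2)$. In $\int Y\Lambda_PQ''$ we integrate by parts, and use
$|Q'|\ls f^\flat$ together with
\begin{equation}\label{ibp}
\int Y|\bQ||\bQ'|f^\flat+\int|Y'||\bQ|^2f^\flat
\ls\de K_2+(\de^2\tau^{1/2}+\Theta^{1/2})K_1^{1/2}\ls\de K_2 .
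\end{equation}
This proves \eqref{dL}.

The kernel of $S$ is even and has integral one. Hence $f-Q=(S_2f')'$, where $S_2$ is the
convolution with a Lipschitz function supported in $[-1,1]$. Both $f-Q$ and $S_2f'$ are
$O(f^\flat)$. Thus
$$
G_+(f)-G_+(Q)=G_+'(Q)(S_2f')'+O\big(\de(f^\flat)^2\big).
$$
Integration by parts and \eqref{ibp} give $\int Y(G_+(f)-G_+(Q))=O(\de K_2)$. Now
integrate \eqref{dL} in $t$ and use $\sigma_+\ge0$.

{\it Step iv) Proof of \eqref{hc}.} We have $D_tQ'=P'+(Sh_1)'$ and
$$
D_tP'=\big(S(f''-U'(a_++f)+h_2)\big)'=O(f^\flat+ke^{-2\kappa x}).
$$
With \eqref{Yw} this gives
$$
\frac d{dt}\int YQ'P'\,dx=\int YP'^2dx+O\big(\sqrt{K_1K_2}+\de K_2\big).
$$
It remains to integrate in $t$.\qed

\section{Examples}

We use two standard consequences of Sturm's theorem, for operators depending
continuously on a parameter with uniformly exponentially converging potentials. The
number of eigenvalues is lower semicontinuous in the parameter. Where it is not locally
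constant, there is a threshold resonance.

\subsection{A polynomial potential}

Let $\varrho=1-\psi^2$ and
$$
U_\lambda(\psi)=\tfrac12(\varrho^2+\lambda\varrho^4).
$$
Then $m_\pm=2$ and $\sigma_\pm=576(4\lambda-1)$. So U1 and U2 hold for $\lambda\ge1/4$.

\begin{pro}
There is $\lambda_*>1/4$ such that U1--U3 hold, with $N=0$, for all
$\lambda\ge\lambda_*$. For $\lambda=\lambda_*$ the kink has a threshold resonance.
\end{pro}
\begin{proof}
We have $H=\mathcal D^*\mathcal D$ with $\mathcal D=\partial_x-b'(s)$. So the positive
eigenvalues of $H$ are the eigenvalues of $\mathcal D\mathcal D^*=-\partial_x^2+4+V_1$.
With $\varrho$ evaluated at $s(x)$,
$$
V_1=(b'^2-bb'')(s)-4=-2\varrho+4\lambda\varrho^3
+\frac{8\lambda^2\varrho^4(1-\varrho)}{1+\lambda\varrho^2}.
$$
For $\lambda=1/4$ we have $V_1<0$, so there is an internal mode.

Now let $\lambda$ be large, and let $[-x_1,x_1]$ be the interval where
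$\varrho\ge\lambda^{-1/2}$. On it, $V_1\ge2\varrho+4(1-\varrho)\ge2$. The identity
$|\varrho'|=2|s|\varrho\sqrt{1+\lambda\varrho^2}$ shows that $x_1$ is bounded below
uniformly in $\lambda$. It also shows that, for $|x|>x_1$,
$$
V_1\ge-2\varrho\ge-2\lambda^{-1/2}e^{-(|x|-x_1)} .
$$
Hence
$$
-\int_{|x|>x_1}V_1f^2dx\le C\lambda^{-1/2}\Big(\|f'\|^2+\int_{-x_1}^{x_1}f^2dx\Big),
$$
and $-\partial_x^2+V_1\ge0$ for large $\lambda$. Take for $\lambda_*$ the supremum of the
parameters for which an internal mode exists.
\end{proof}

\subsection{Potentials close to the Ginzburg--Landau potential}

\begin{pro}
There are even potentials $U$, arbitrarily close to $U_0=(1-\psi^2)^2/4$ in $C^2[-1,1]$
and quadratic near $\pm1$, which satisfy U1--U3 and have exactly one internal mode and an
even threshold resonance.
\end{pro}
\begin{proof}
Let $V_0=-3\sech^2(x/\sqrt2)$. The operator $-\partial_x^2+V_0$ has the eigenvalues $-2$
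and $-1/2$, and $-\partial_x^2+\lambda V_0$ has a third eigenvalue for every $\lambda>1$.

Let $\lambda_L$ be the largest $\lambda$ for which $-\partial_x^2+\lambda\zeta_LV_0$ has at
most two eigenvalues, and put $V_L=\lambda_L\zeta_LV_0$. Then $\lambda_L\to1$ as
$L\to\infty$. For large $L$, the operator $-\partial_x^2+V_L$ has two eigenvalues, tending
to $-2$ and $-1/2$. It also has a resonance, which has two zeros and is therefore even.

Let $-m^2$ be the lowest eigenvalue, and let $\phi>0$ be its eigenfunction with
$\int\phi=2$. As in the usual reconstruction of a model from its zero mode \cite{ChL},
define
$$
s(x)=\int_0^x\phi,\qquad U(s(x))=\tfrac12\phi(x)^2 .
$$
Then $s''=U'(s)$, $U''(s)=m^2+V_L$ and $U'''(s)=V_L'/\phi$. For $|x|>2L$ we have
$\phi=m(1-|s|)$. So $U=m^2(1-|\psi|)^2/2$ near $\pm1$, and we extend $U$ by this formula.
Thus U1 and U2 hold. As $L\to\infty$, $s\to\tanh(x/\sqrt2)$ and $V_L\to V_0$ uniformly.
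Hence $U\to U_0$ in $C^2[-1,1]$, and $4\mu_1^2\to6>2$.

It remains to check \eqref{FGR}. For every $\ve>0$ and all large $L$,
$$
|V_L'|\ls e^{-\sqrt2|x|},\qquad\phi\gtrsim e^{-(\sqrt2+\ve)|x|},\qquad
\vp_1^2\ls e^{-(\sqrt2-\ve)|x|}.
$$
The Jost solutions at the energy $4\mu_1^2$ are uniformly bounded and converge pointwise.
By dominated convergence, it suffices to check that the corresponding integral for $U_0$
is nonzero. This is known \cite{MM,CLY}; we include the computation.

Let $r=x/\sqrt2$, $\mathrm t=\tanh r$ and $K=\sqrt8$. The Jost solution is a multiple of
$e^{iKr}(3\mathrm t^2-3iK\mathrm t-9)$, and $U_0'''(s)\vp_1^2$ is a multiple of
$\mathrm t^3(1-\mathrm t^2)$. The integrals
$I_n=\int\mathrm t^n(1-\mathrm t^2)e^{iKr}dr$ satisfy
$$
(n+2)I_{n+1}=nI_{n-1}+iKI_n,\qquad I_0=\frac{\pi K}{\sinh(\pi K/2)} .
$$
Hence $I_3=0$, $I_4=-3I_0/5$ and $I_5=-iKI_0/10$, so that
$$
3I_5-3iKI_4-9I_3=\tfrac32iKI_0\ne0 .
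$$
For $\Upsilon_1$ take the real or the imaginary part of the Jost solution.
\end{proof}

\end{document}
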